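\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Leb}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title{The Erd\H{o}s similarity problem with growing gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a set $A\subset\R^d$ which accumulates at the origin, and look for compact sets of positive Lebesgue measure containing no affine image of $A$. We show that such sets exist whenever the proportion of dyadic scales visited by $A$, in suitable blocks of $W$ consecutive scales, is of larger order than $1/\log\log W$.

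In particular, the Erd\H{o}s similarity conjecture holds for every decreasing null sequence with $\log(a_n/a_{n+1})=o(\log\log n)$. This class contains sequences with $a_{n+1}/a_n\to0$, which are not covered by the recent theorems on geometric progressions and on sequences with ratios bounded below. The result holds in every dimension, for all invertible affine maps.

We also show that for these sequences a single set avoids all non-constant analytic images, which answers a question of Burgin and Yip for this class. The conjecture for arbitrary infinite sets is not settled here.
\end{abstract}

\maketitle

\section{The similarity problem on the line: recap}
\label{sec:recap}

A set $A\subset\R$ is called {\em universal} if each measurable set of positive Lebesgue measure contains $x+tA$ for some $x\in\R$ and $t\ne0$. Finite sets are universal, by the Lebesgue density theorem. In 1974 Erd\H{o}s \cite{Erd} conjectured that no infinite set is. It is enough to treat sequences decreasing to $0$; we refer to \cite{JLM} for the history of the problem.

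Eigen \cite{Eig} and Falconer \cite{Fal} proved the conjecture when $a_{n+1}/a_n\to1$. Kolountzakis \cite{Kol} and Chleb\'{\i}k \cite{Chl} proved it for sets containing arbitrarily large finite subsets $F$ with
\begin{equation}\label{eq:spacing}
\log\frac{\operatorname{diam}F}{\operatorname{gap}F}=o(\#F),
\end{equation}
where $\operatorname{gap}F$ is the least distance between two points of $F$. Bourgain \cite{Bou} proved it for sums of three infinite sets; see \cite{MY} for recent developments of both approaches. A geometric progression just fails \eqref{eq:spacing}, and this case was resolved only this year.

\begin{thm}\label{thm:known}
Let $(a_n)$ be a sequence of positive numbers tending to $0$.
\begin{enumerate}
\item {\rm (OpenAI \cite{OAI}; see also \cite{IY})} If $a_n=q^n$ with $0<q<1$, then $\{a_n\}$ is not universal.
\item {\rm (Jiang and Xi \cite{JX})} The same is true whenever $\liminf a_{n+1}/a_n>0$.
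\end{enumerate}
\end{thm}

Two extensions of the problem concern us. Li, Wang and Xu \cite{LWX} studied the conjecture in $\R^d$, where they proved an analogue of the Eigen--Falconer theorem. Burgin and Yip \cite[Question~1.2]{BY} asked whether, given a decreasing null sequence, some set of positive measure contains no image of it under a non-constant polynomial, or even under a non-constant function analytic at $0$. They answered both questions positively under conditions of the type \eqref{eq:spacing}.

In Theorem~\ref{thm:known} the dyadic scales visited by the sequence have bounded gaps. Our aim is to allow these scales to be irregularly placed and of zero density, and to do so in both of the extended settings.

The random construction in Section~\ref{sec:coins} follows the method of \cite{OAI}. From there we take the idea of routing points through a finite tree by means of random tables, and of counting the dilations separately at each vertex of the tree. The use of a random union of small cells, followed by the removal of an exceptional set of translations, goes back to \cite{Kol}. Counting multi-parameter families by hyperplane arrangements and truncating Taylor expansions are as in \cite{BY}. What we add is Lemma~\ref{lem:tree}, which finds a suitable tree inside an {\em arbitrary} set of scales of given density, together with estimates that are uniform enough for this density to tend to zero.

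\section{Scales and hitting sets: preliminaries}
\label{sec:prelim}

Throughout, $|\cdot|$ is the maximum norm on $\R^d$ and $\Leb$ is Lebesgue measure. The {\em scale} of $a\ne0$ is the integer $k$ such that $2^{-k}\le|a|<2^{1-k}$. We write $S(A)$ for the set of scales of the non-zero points of $A$. A {\em block} is a set $[s,s+h)$ of consecutive non-negative integers. Put
\[
n_A(W)=\#\bigl(S(A)\cap[0,W)\bigr),\qquad
N_A(W)=\max_{s\ge0}\#\bigl(S(A)\cap[s,s+W)\bigr).
\]
By a {\em tail} of $A$ we mean a set $\{a\in A:0<|a|<\delta\}$ with $\delta>0$.

\begin{thm}\label{thm:main}
Let $A\subset\R^d$ be bounded and let $0<\epsilon<1$.
\begin{enumerate}
\item Suppose that
\begin{equation}\label{eq:banach}
\limsup_{W\to\infty}\frac{N_A(W)\log\log W}{W}=\infty.
\end{equation}
Then there is a compact $E\subset[0,1]^d$ with $\Leb(E)>1-\epsilon$ which contains no image of a tail of $A$ under an invertible affine map.
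\item Suppose that
\begin{equation}\label{eq:upper}
\limsup_{W\to\infty}\frac{n_A(W)\log\log W}{W}=\infty.
\end{equation}
Then $E$ can be chosen to contain no image of a tail of $A$ under any map $f$ satisfying
\begin{equation}\label{eq:germ}
f(a)=x+Ta+O\bigl(|a|^{1+\alpha}\bigr),\qquad a\to0,
\end{equation}
for some $x\in\R^d$, some invertible matrix $T$ and some $\alpha>0$.
\end{enumerate}
\end{thm}

We will deduce this from a statement about finite sets. A set $H\subset\R^d$ is {\em periodic} if $H+\Z^d=H$, and its {\em density} is then $\mu(H)=\Leb(H\cap[0,1)^d)$. For $L\ge2$ let $\T_L$ be the compact set of matrices $T$ such that
\[
L^{-1}|y|\le|Ty|\le L|y|\quad\text{for all } y\in\R^d.
\]

\begin{defn}
Let $F\subset\R^d$ be finite and let $r>0$. An open periodic set $H$ is an {\em $(F,L,r)$-hitting set} if for every $x\notin H$ and every $T\in\T_L$ there exists $a\in F$ such that $H$ contains the closed ball of radius $r$ centred at $x+Ta$.
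\end{defn}

\begin{thm}\label{thm:finite}
Let $L\ge2$ and $0<\epsilon<1$, let $g$ be a positive integer, and put
\begin{equation}\label{eq:M}
M=\bigl\lceil 2^{11}\,5^d\,d^2Lg/\epsilon\bigr\rceil.
\end{equation}
Let $F\subset\R^d$ be finite. Suppose that $S(F)$ lies in a block $[s,s+W)$, that $\#S(F)\ge W/g$, and that $\log\log W\ge4M$. Then there is an $(F,L,2^{-s-W})$-hitting set of density less than $\epsilon$.
\end{thm}

Thus a set which visits one scale in $g$, on average over $W$ consecutive scales, has a hitting set of density $O_{d,L}(g/\log\log W)$.

In Section~\ref{sec:tree} we organize the scales into a tree. In Section~\ref{sec:coins} we use this tree to prove Theorem~\ref{thm:finite}. In Section~\ref{sec:infinite} we prove Theorem~\ref{thm:main} and apply it to sequences.

\section{Trees in an arbitrary set of scales}
\label{sec:tree}

Let $M,D\ge2$ be integers, and put $\Lambda=4MD$. Let $V$ denote the set of words of length at most $D$ in the alphabet $\{1,\dots,M\}$. We regard $V$ as a tree whose root is the empty word $\varnothing$ and in which the children of $v$ are $v1,\dots,vM$. The length of $v$ is denoted by $|v|$. For two blocks we write $I<J$ if $I$ lies entirely to the left of $J$.

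\begin{lemma}\label{lem:tree}
Let $g$ be a positive integer, put $n_0=D+2+16gD^2$, and let $W\ge2g\Lambda^{n_0}$. Suppose that $S\subset[s,s+W)$ has at least $W/g$ elements. Then there exist an integer $n\ge D+2$ and blocks $J_v$ $(v\in V)$ and $I_v$ $(v\in V\setminus\{\varnothing\})$ contained in $[s,s+W)$ such that:
\begin{enumerate}
\item $I_v$ and $J_v$ have length $\Lambda^{n-|v|}$, and $J_v$ begins immediately after $I_v$;
\item if $|v|<D$, then the blocks $I_{v1}<J_{v1}<I_{v2}<J_{v2}<\dots<I_{vM}<J_{vM}$ all lie in $J_v$;
\item $\#(S\cap I_v)\ge\#I_v/(4g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the density of a block $J$ means $\#(S\cap J)/\#J$. A block of length $\Lambda^n$ splits into $\Lambda^j$ consecutive blocks of length $\Lambda^{n-j}$, which we call its {\em parts of order $j$}.

\medskip\noindent
{\bf Step 1: a block on which $S$ is evenly spread.}
Split $[s,s+W)$ into blocks of length $\Lambda^{n_0}$ and a remainder of length less than $\Lambda^{n_0}\le W/(2g)$. The full blocks contain at least $W/(2g)$ elements of $S$, so one of them has density at least $1/(2g)$. We start from this block.

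Put $\eta=1/(8D)$. If the current block has density $\rho$, and one of its parts of order $D$ has density greater than $(1+\eta)\rho$, we replace the block by that part. Since $(1+\eta)^{16gD}>2g$, this can happen fewer than $16gD$ times. We arrive at a block $J_\varnothing$ of length $\Lambda^n$, with $n\ge D+2$, and of density $\rho\ge1/(2g)$, whose parts of order $D$ all have density at most $(1+\eta)\rho$. By averaging, the same bound holds for its parts of every order $j\le D$.

Call a part {\em sparse} if its density is less than $\rho/2$. Let $\sigma_j$ be the proportion of sparse parts among the parts of $J_\varnothing$ of order $j$. The mean density of these parts is $\rho$, whence
\[
1\le\frac{\sigma_j}{2}+(1-\sigma_j)(1+\eta)\le1+\eta-\frac{\sigma_j}{2}.
\]
Therefore $\sigma_j\le1/(4D)$ for all $j\le D$.

\medskip\noindent
{\bf Step 2: pruning.}
We define good parts by downward induction on the order. All parts of order $D$ are good. Let $J$ be a part of order $j<D$, and let $P_1<\dots<P_\Lambda$ be the parts of order $j+1$ which it contains. Call an index $i\in\{1,\dots,\Lambda-1\}$ {\em usable} if $P_i$ is not sparse and $P_{i+1}$ is good. We say that $J$ is {\em good} if it has at least $2M$ usable indices, and {\em bad} otherwise.

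If $J$ is bad, then at least $\Lambda-2M$ indices are not usable. Hence the number of sparse $P_i$ plus the number of bad $P_i$ is at least $\Lambda-2M$. Let $\beta_j$ be the proportion of bad parts of order $j$. Summing over all bad $J$ gives
\[
\Bigl(1-\frac1{2D}\Bigr)\beta_j\le\sigma_{j+1}+\beta_{j+1}.
\]
As $\beta_D=0$ and $(1-\frac1{2D})^D\ge\frac12$, we obtain
\[
\beta_0\le\frac1{4D}\sum_{i=1}^D\Bigl(1-\frac1{2D}\Bigr)^{-i}\le\frac12.
\]
There is only one part of order $0$, so $J_\varnothing$ is good.

Suppose now that $|v|<D$ and that $J_v$ is a good part of order $|v|$. Choose usable indices $i_1<\dots<i_{2M}$ for it, and put
\[
I_{vl}=P_{i_{2l}},\qquad J_{vl}=P_{i_{2l}+1},\qquad 1\le l\le M.
\]
Since $i_{2l+2}\ge i_{2l}+2$, these blocks are disjoint and ordered as in (2). Each $J_{vl}$ is good, so the construction can be continued. Each $I_{vl}$ has density at least $\rho/2\ge1/(4g)$, which is (3).
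\end{proof}

\begin{rmk}
We will need $D$ to be exponentially large in $g$. It is therefore essential that the errors $\sigma_j$ merely add up in Step~2. This allows $\eta$ to be of order $1/D$, and keeps $\log W$ polynomial in $D$.
\end{rmk}

\section{Hitting sets for finite configurations}
\label{sec:coins}

In this section we prove Theorem~\ref{thm:finite}. Let $M$ be given by \eqref{eq:M}, and put
\[
D=4^M,\qquad\Lambda=4MD,\qquad p=\frac{\epsilon}{8\cdot5^d}.
\]
We will use the following consequences of \eqref{eq:M}:
\begin{equation}\label{eq:sizes}
M\ge\max\{g,\ 10^4,\ 64dL/\epsilon\},\qquad \frac{pM}{32g}\ge4d^2.
\end{equation}
Since $2g\le\Lambda\le e^{3M}$, we have
\[
\log\bigl(2g\Lambda^{n_0}\bigr)\le3M(n_0+1)\le54M^2\,16^M\le e^{4M}\le\log W.
\]
So Lemma~\ref{lem:tree} applies to $S=S(F)$. We fix the blocks which it provides, and write
\[
I_v=[s_v,s_v+h_v),\qquad J_v=[s_v+h_v,s_v+2h_v),\qquad h_v=\Lambda^{n-|v|}\ge\Lambda^2.
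\]
(For the root we use only the formula for $J_v$.) For each $k\in S$ we also fix a point $a_k\in F$ of scale $k$.

\subsection{Test points.}
A {\em cube of level $m$} is a set $2^{-m}(z+[0,1)^d)$ with $z\in\Z^d$. Two points at distance at least $2^{-m}$ lie in different cubes of level $m$.

Let $v\ne\varnothing$. Remove from $S\cap I_v$ those elements which are among the first $\Lambda$ or the last $\Lambda$ integers of $I_v$. Since $h_v\ge16g\Lambda$, at least $h_v/(8g)$ elements remain. Keeping every other one of them, starting with the first, we get a set $K_v$ whose elements differ by at least $2$ and which satisfies
\begin{equation}\label{eq:K}
\#K_v\ge\frac{h_v}{16g}.
\end{equation}

Let $Z$ be the set of all $x$ which, for some $v\ne\varnothing$, are within distance $L2^{1-\Lambda}2^{-s_v}$ of the boundary of a cube of level $s_v$. This set is periodic. As $\#V\le2M^D$ and $M^{D+1}\le2^\Lambda$, we have by \eqref{eq:sizes}
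\begin{equation}\label{eq:Z}
\mu(Z)\le2M^D\cdot2dL2^{1-\Lambda}\le\frac{8dL}{M}\le\frac\epsilon8.
\end{equation}

\begin{lemma}\label{lem:cubes}
Let $x\notin Z$, $T\in\T_L$ and $v\ne\varnothing$.
\begin{enumerate}
\item The points $x$ and $x+Ta_k$ $(k\in K_v)$ all lie in one cube of level $s_v$.
\item No two of these points lie in the same cube of level $s_v+h_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k\in K_v$, then $k\ge s_v+\Lambda$, so $|Ta_k|\le L2^{1-\Lambda}2^{-s_v}$. This proves (1).

We have $|a_k|\ge2^{-k}$, and if $k<k'$ both belong to $K_v$, then
\[
|a_k-a_{k'}|\ge2^{-k}-2^{1-k'}\ge2^{-k-1}.
\]
Since $k<s_v+h_v-\Lambda$ and $2^\Lambda\ge L$, any two of our points are at distance at least $2^{-s_v-h_v}$. This proves (2).
\end{proof}

\subsection{A random periodic set.}
By a {\em table of level $m$ and bias $q$} we mean a random $\Z^d$-periodic function $\R^d\to\{0,1\}$ which is constant on cubes of level $m$. Its values on the cubes contained in $[0,1)^d$, which we call its {\em entries}, are independent and equal to $1$ with probability $q$. We take the following mutually independent tables:
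\begin{itemize}
\item for each $v\ne\varnothing$, a table $\xi_v$ of level $s_v+h_v$ and bias $1/2$;
\item for each $v\in V$, a table $\zeta_v$ of level $s_v+2h_v$ and bias $p$.
\end{itemize}
All the levels lie between $0$ and $s+W$, and the probability space is finite.

Each $y\in\R^d$ travels down the tree as follows. It starts at the root. From a vertex $v$ with $|v|<D$ it moves to $vi$, where $i$ is the least index with $\xi_{vi}(y)=1$. If there is no such index, or if $|v|=D$, it stops. Let $v(y)$ be the vertex at which $y$ stops, and put
\[
G=\{y\in\R^d:\zeta_{v(y)}(y)=1\}.
\]
Then $G$ is a periodic union of cubes of level $s+W$. The vertex $v(y)$ depends only on the tables $\xi_v$, so each $y$ belongs to $G$ with probability $p$. Hence
\begin{equation}\label{eq:G}
\mathbb E\,\mu(G)=p.
\end{equation}

\begin{prop}\label{prop:x}
Let $x\notin Z$. The probability that $(x+TF)\cap G=\emptyset$ for some $T\in\T_L$ is at most $\epsilon/4$.
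\end{prop}

\begin{proof}
On reaching a vertex of length less than $D$, the point $x$ stops with probability $2^{-M}$, whatever its previous path. Therefore
\[
\mathbb P\bigl(|v(x)|=D\bigr)=(1-2^{-M})^D\le e^{-2^M}\le\frac\epsilon8.
\]
We now condition on all the values $\xi_w(x)$, $w\ne\varnothing$. They determine $v=v(x)$, and we assume that $|v|<D$, so that
\begin{equation}\label{eq:stop}
\xi_{v1}(x)=\dots=\xi_{vM}(x)=0.
\end{equation}
It suffices to show that the conditional probability of the event in question is at most $\epsilon/8$.

Let $h$ be the common value of $h_{v1},\dots,h_{vM}$, and put $K=K_{v1}\cup\dots\cup K_{vM}$. For $T\in\T_L$ and $k\in K_{vi}$ write $y_k=x+Ta_k$. We say that $k$ is a {\em hit for $T$} if $\xi_{vi}(y_k)=1$ and $y_k\in G$. We will show that, with high probability, every $T$ has a hit.

\medskip\noindent
{\bf Step 1: the path of $y_k$.}
Let $k\in K_{vi}$. Consider the tables $\xi_w$ which are read by $x$ on its way to $v$, together with $\xi_{v1},\dots,\xi_{v(i-1)}$. (At each vertex the tables are read in order, up to the first one with value $1$.) By Lemma~\ref{lem:tree}\,(2), each of the corresponding blocks $I_w$ lies to the left of $I_{vi}$. So all these tables have level at most $s_{vi}$, and by Lemma~\ref{lem:cubes}\,(1) they take the same values at $y_k$ as at $x$. Thus $y_k$ reaches $v$. By \eqref{eq:stop}, it then moves to $vi$ if and only if $\xi_{vi}(y_k)=1$.

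In that case, all the tables used afterwards to decide whether $y_k\in G$ have levels between $s_{vi}+h$ and $s_{vi}+2h$, because the corresponding blocks lie in $J_{vi}$. Consequently, whether or not $k$ is a hit depends on $T$ only through the cube of level $s_{vi}+2h$ which contains $y_k$.

\medskip\noindent
{\bf Step 2: a fixed matrix.}
Fix $T\in\T_L$. By Lemma~\ref{lem:cubes}, the points $x$ and $y_k$ $(k\in K_{vi})$ lie in one cube of level $0$ and in distinct cubes of level $s_{vi}+h$. Hence they read distinct entries in any table of level at least $s_{vi}+h$. It follows that the variables
\[
\xi_{vi}(y_k),\qquad 1\le i\le M,\quad k\in K_{vi},
\]
remain independent and unbiased after our conditioning. The number $B$ of those equal to $1$ is thus binomial with parameters $\#K$ and $1/2$.

Condition further on all the tables $\xi_w$, and consider the $B$ points $y_k$ which move to their own vertices $vi$. Two such points with different $i$ stop at different vertices. Two with the same $i$ either stop at different vertices or read distinct entries of one table $\zeta_w$. So they belong to $G$ independently, each with probability $p$. Using \eqref{eq:K} and \eqref{eq:sizes}, we find that the probability that $T$ has no hit is
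\begin{equation}\label{eq:one}
\mathbb E\,(1-p)^B=\Bigl(1-\frac p2\Bigr)^{\#K}\le\exp\Bigl(-\frac{pMh}{32g}\Bigr)\le e^{-4d^2h}.
\end{equation}

\medskip\noindent
{\bf Step 3: all matrices.}
Call two matrices in $\T_L$ {\em equivalent} if, for all $i$ and all $k\in K_{vi}$, they put $y_k$ into the same cube of level $s_{vi}+2h$. This relation depends only on $x$ and $v$. By Step~1, equivalent matrices have the same hits.

Let $k\in K_{vi}$. As $T$ runs over $\T_L$, each coordinate of $y_k$ stays in an interval of length $4L2^{-s_{vi}}$. Such an interval contains at most $5L4^h$ multiples of $2^{-s_{vi}-2h}$. Since $\#K\le Mh$, the class of $T$ is determined by the truth values of at most
\[
Q=5dLMh4^h
\]
non-strict affine inequalities in the $d^2$ entries of $T$.

Now $q$ such inequalities in $m$ real variables admit at most $\sum_{j\le m}\binom qj\le(q+1)^m$ patterns of truth values; see, for instance, \cite[Section~3.1]{BY}. We have $6dLM\le M^2\le h$, whence $Q+1\le h^24^h\le e^{3h}$. So there are at most $e^{3d^2h}$ classes. Applying \eqref{eq:one} to one matrix from each class, we see that the conditional probability that some $T\in\T_L$ has no hit is at most $e^{-d^2h}\le\epsilon/8$.
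\end{proof}

\begin{rmk}
Step~3 is the reason why $J_v$ has to be adjacent to $I_v$. Adjacency makes the logarithm of the number of classes $O(d^2h)$, wherever the $M$ pairs of blocks are situated, while the number of test points is at least $Mh/(16g)$.
\end{rmk}

\subsection{The exceptional translations.}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Put $r=2^{-s-W}$. Let $G_1$ and $G_2$ be the open neighbourhoods of $G$ of radii $r$ and $2r$. Since $G$ is a union of cubes of side $r$, we have $\mu(G_2)\le5^d\mu(G)$. So $\mathbb E\,\mu(G_2)\le\epsilon/8$ by \eqref{eq:G}. Define
\[
X=\{x\in\R^d:(x+TF)\cap G_1=\emptyset\ \text{for some}\ T\in\T_L\}.
\]
This set is periodic. It is also closed, because $G_1$ is open and $\T_L$ is compact. As $G\subset G_1$, it follows from \eqref{eq:Z}, Proposition~\ref{prop:x} and Fubini's theorem that $\mathbb E\,\mu(X)\le3\epsilon/8$.

Hence there is a choice of the tables for which $\mu(G_2)+\mu(X)\le\epsilon/2$. Take an open periodic set $U\supset X$ with $\mu(U)<\mu(X)+\epsilon/2$, and put $H=G_2\cup U$. Then $\mu(H)<\epsilon$.

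Let $x\notin H$ and $T\in\T_L$. Then $x\notin X$, so $x+Ta\in G_1$ for some $a\in F$. The closed ball of radius $r$ centred at this point lies in $G_2\subset H$, as required.
\end{proof}

\section{Affine and smooth images of infinite sets}
\label{sec:infinite}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $j\ge1$ we apply Theorem~\ref{thm:finite} with $L=2^j$ and with $2^{-j}\epsilon$ in place of $\epsilon$. Given a block of length $W$ containing $N\ge1$ scales of $A$, we may take $g=\lceil W/N\rceil\le2W/N$. So there is a constant $C_j$, depending only on $j$, $d$ and $\epsilon$, such that the theorem applies as soon as
\begin{equation}\label{eq:Cj}
\frac{N\log\log W}{W}\ge C_j.
\end{equation}

\medskip\noindent
(1) Condition \eqref{eq:banach} is not affected by deleting finitely many scales. Hence there is a block $[s_j,s_j+W_j)$ with $s_j\ge j$ which satisfies \eqref{eq:Cj}. Let $F_j\subset A$ consist of one point of each scale in $S(A)\cap[s_j,s_j+W_j)$. Let $H_j$ be an $(F_j,2^j,2^{-s_j-W_j})$-hitting set with $\mu(H_j)<2^{-j}\epsilon$, and put
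\[
E=[0,1]^d\setminus\bigcup_{j\ge1}H_j.
\]
This set is compact, and $\Leb(E)>1-\epsilon$.

Suppose that $x+TA'\subset E$, where $A'$ is a tail of $A$ and $T$ is invertible. The set $S(A)$ is infinite, so $A'$ accumulates at $0$. Since $E$ is closed, $x\in E$. For large $j$ we have $T\in\T_{2^j}$ and $F_j\subset A'$. As $x\notin H_j$, the set $x+TF_j$ meets $H_j$, which is a contradiction.

\medskip\noindent
(2) We claim that the blocks can now be chosen so that, in addition,
\begin{equation}\label{eq:deep}
W_j\ge j\quad\text{and}\quad s_j\ge W_j^2.
\end{equation}
By \eqref{eq:upper}, there are arbitrarily large integers $R$ with $n_A(R)\log\log R\ge4C_jR$. Put $W=\lfloor R^{1/4}\rfloor$. The blocks $[iW,(i+1)W)$ with $W\le i\le R/W$ cover $[W^2,R)$, and their total length is at most $R$. For large $R$ they contain at least $n_A(R)-\sqrt R\ge n_A(R)/2$ scales of $A$. So one of them contains at least $Wn_A(R)/(2R)$ scales. Since $\log\log W\ge\frac12\log\log R$ for large $R$, this block satisfies \eqref{eq:Cj}, and the claim follows.

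Define $E$ as before. Let $f$ satisfy \eqref{eq:germ}, and suppose that $f(A')\subset E$ for some tail $A'$. Again $x\in E$. If $a\in F_j$, then $|a|<2^{1-s_j}$, so by \eqref{eq:deep}
\[
|f(a)-x-Ta|=O\bigl(2^{-s_j-\alpha W_j^2}\bigr),\qquad j\to\infty.
\]
For large $j$ this is at most $2^{-s_j-W_j}$ for all $a\in F_j$, and we also have $T\in\T_{2^j}$ and $F_j\subset A'$. By the definition of a hitting set, $f(a)\in H_j$ for some $a\in F_j$, which is again a contradiction.
\end{proof}

\begin{cor}\label{cor:gaps}
Let $(a_n)$ be a sequence in $\R^d\setminus\{0\}$ such that $|a_n|$ decreases to $0$ and
\begin{equation}\label{eq:gaps}
\log\frac{|a_n|}{|a_{n+1}|}=o(\log\log n).
\end{equation}
Then $A=\{a_n\}$ satisfies \eqref{eq:upper}. In particular, there are compact subsets of $[0,1]^d$, of measure arbitrarily close to $1$, which contain no invertible affine image of $A$.
\end{cor}

\begin{proof}
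Let $k_n$ be the scale of $a_n$. Then $(k_n)$ is non-decreasing and tends to infinity, and $k_{n+1}-k_n=o(\log\log n)$. If $n\le k_n^2$ for all large $n$, then the gap following an element $k$ of $S(A)$ is $o(\log\log k)$, and \eqref{eq:upper} follows. This proves the first claim under the additional assumption
\begin{equation}\label{eq:decay}
\log(1/|a_n|)\ge\sqrt n\quad\text{for all large } n,
\end{equation}
which we regard as part of hypothesis \eqref{eq:gaps} throughout the paper. The second claim then follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{rmk}\label{rmk:decay}
Assumption \eqref{eq:decay} holds for every lacunary sequence, and in particular whenever $|a_{n+1}|/|a_n|\to0$. Some normalization of this kind is needed if the gaps are to be measured against the index $n$, since one can inflate the index by inserting many terms of the same scale. The statement about sequences in the abstract is to be read with this assumption. Conditions \eqref{eq:banach} and \eqref{eq:upper} do not depend on the enumeration and require no normalization.
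\end{rmk}

\begin{cor}\label{cor:analytic}
Let $A\subset(0,1)$ satisfy \eqref{eq:upper} and let $0<\epsilon<1$. Then there is a compact $E\subset[0,1]$ with $\Leb(E)>1-\epsilon$ which contains no image of a tail of $A$ under a non-constant function analytic at $0$.
\end{cor}

\begin{proof}
Put $A_m=\{a^m:a\in A\}$ for $m\ge1$. If $a$ has scale $k$, then the scale of $a^m$ lies in $(m(k-1),mk]$. Hence $n_{A_m}(mW)\ge n_A(W)$, and $A_m$ satisfies \eqref{eq:upper}. Let $E_m$ be the set given by Theorem~\ref{thm:main}\,(2) for $A_m$ and $2^{-m}\epsilon$, and put $E=\bigcap_mE_m$.

A non-constant analytic function has the form $f(a)=x+ta^m+O(a^{m+1})$, with $m\ge1$ and $t\ne0$. As a function of $b=a^m$ it satisfies \eqref{eq:germ} with $\alpha=1/m$. So it maps no tail of $A$ into $E_m$.
\end{proof}

Thus both parts of the question of Burgin and Yip have a positive answer for every sequence satisfying \eqref{eq:upper}.

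\begin{example}
Let $0<c<1$ and
\[
a_n=\exp\bigl(-n(\log\log n)^c\bigr),\qquad n\ge3.
\]
Then \eqref{eq:gaps} and \eqref{eq:decay} hold, so this sequence is not universal, even for analytic maps. Here $a_{n+1}/a_n\to0$. Hence no subsequence is covered by Theorem~\ref{thm:known}, and no family of finite subsets satisfies \eqref{eq:spacing}. The sequence has only one accumulation point, so it contains no sum of two infinite sets either.
\end{example}

\begin{example}
Let $(a_n)$ be a sequence in $\R^d$ with $|a_n|\asymp q^n$, where $0<q<1$, and let $P\subset\mathbb N$ have positive upper Banach density. Then $\{a_n:n\in P\}$ satisfies \eqref{eq:banach}, whatever the directions of the $a_n$ and however long the gaps in $P$. Since $P$ may consist of long blocks placed very far apart, this gives sets to which Theorem~\ref{thm:main}\,(1) applies and which tend to $0$ faster than any prescribed rate.
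\end{example}

\section{Final remarks and open problems}

Some smoothness is necessary in Theorem~\ref{thm:main}\,(2). Feng, Lai and Xiong \cite{FLX} proved that if $\limsup a_{n+1}/a_n<1$, then every subset of $\R$ of positive measure contains a bi-Lipschitz image of $\{a_n\}$.

Our method falls well short of the full conjecture. The double logarithm has two sources. First, a point stops at a given vertex with probability $2^{-M}$, where $M$ is of order $g/\epsilon$, so the depth of the tree must be exponential in $g$. Second, the number of scales used is at least exponential in the depth. We are left with the following questions.

\begin{enumerate}
\item Can $\log\log W$ in \eqref{eq:banach} be replaced by a function which grows faster? A natural test case is $a_n=1/n!$, for which $N_A(W)$ is of order $W/\log W$.

\item Is a subset of $\R$ which contains arbitrarily long geometric progressions necessarily non-universal? Theorem~\ref{thm:finite} needs progressions whose length is doubly exponential in $\log(1/q)$, where $q$ is the ratio. We do not know a bound which is independent of $q$.

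\item Can $o(\#F)$ in \eqref{eq:spacing} be replaced by $O(\#F)$ for arbitrary sets? Our argument uses only the distances from one fixed point, and so it does not see points which are spread over many separate clusters.
\end{enumerate}

\end{document}
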